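\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\title[Conjugacy of iwip automorphisms]{Conjugacy of iwip automorphisms in polynomial time, uniformly in the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theor}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\phi{\varphi}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\core}{core}
\newcommand{\tG}{\widetilde\Gamma}

\begin{document}

\begin{abstract}
We show that conjugacy of iwip elements of $\Out(F_N)$ is decidable in time bounded by a single polynomial in $N$ and the word lengths of the elements. The algorithm also finds all conjugators, centralizers and roots.
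\end{abstract}

\maketitle

\section{Introduction}

An element $\phi\in\Out(F_N)$, where $N\ge2$, is \emph{irreducible} if it preserves no nontrivial proper free factor system. It is \emph{fully irreducible}, or an \emph{iwip}, if all its positive powers are irreducible. Iwips are the counterparts of pseudo-Anosov mapping classes. The two basic algorithmic problems about them are to recognize them and to classify them up to conjugacy.

Kapovich solved the first problem in~\cite{Ka14}. With an appendix by Bell, he later gave an algorithm~\cite{Ka19} that, for fixed $N$, is polynomial in the lengths of the images of the generators of $F_N$, and so exponential in the word length of $\phi$. The second problem is decidable by work of Sela~\cite{Se} and Los~\cite{Lo}. Other solutions are due to Lustig~\cite{Lu}, Francaviglia and Martino~\cite{FM}, and Pfaff and Tsang~\cite{PT}. We know of no polynomial bound for it in the literature. For comparison, a pseudo-Anosov mapping class of a fixed surface can be recognized, and its foliations computed, in time polynomial in its word length~\cite{BW,MSTY}. Baroni~\cite{Ba} made the recognition polynomial in the complexity of the surface as well.

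We solve the conjugacy problem for iwips with a bound of this last, uniform, kind. An automorphism will be given by straight-line programs for the images of the generators (see Section~\ref{s:words}). A product of $t$ Nielsen automorphisms has such a description of size $O(N+t)$.

\begin{theor}\label{thm:A}
There is a deterministic algorithm that, given $N\ge2$ and $\phi,\psi\in\Out(F_N)$ with $\phi$ irreducible of infinite order, computes a possibly empty list $\theta_1,\dots,\theta_r\in\Out(F_N)$ such that
\[
\{\theta : \theta\phi\theta^{-1}=\psi\}=\theta_1\langle\phi\rangle\cup\dots\cup\theta_r\langle\phi\rangle .
\]
Its running time is bounded by a polynomial in the size of the input, and this polynomial does not depend on $N$.
\end{theor}

The theorem applies to every iwip $\phi$. It also gives uniform polynomial time algorithms for centralizers, for roots, and for isomorphism of mapping tori with first Betti number one (Corollary~\ref{cor:roots}). The hypothesis on $\phi$ is a promise, which the algorithm does not check. Some hypothesis is to be expected: when $N$ varies, conjugacy of arbitrary elements of $\Out(F_N)$ is at least as hard as graph isomorphism (Proposition~\ref{prop:GI}). We make no attempt to optimize the polynomial.

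The number of marked graphs adjacent to a given one can be exponential in $N$, so we cannot search through Outer space. In fact, train-tracks occur only in the proof of correctness. The algorithm produces a long segment of the stable lamination, locates in it the points where two asymptotic leaves merge, and lists the return words to certain subwords that start near these points. The key step, Proposition~\ref{prop:match}, is that every conjugator, up to a power of $\phi$, carries one of polynomially many such lists for $\phi$ to one of the lists for $\psi$.

Return words, ordered by first appearance, were used by Durand~\cite{Du} to characterize substitutive sequences, and by Durand and Leroy~\cite{DL} to decide isomorphism of substitution subshifts. Barge and Diamond~\cite{BD} used asymptotic leaves as canonical base-points for tiling spaces. We take both ideas from that theory. We also need to fold graphs with compressed labels. Linton~\cite{Lin} did this in polynomial time for a fixed number of generators, using work of Je\.z~\cite{Je1}. In Section~\ref{s:words} we allow the number of generators to vary.

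\section{Compressed words and labelled graphs}\label{s:words}

Fix a basis $a_1,\dots,a_N$ of $F_N$. For a word $w$, we write $|w|$ for its length, $w[i,j)$ for the subword between positions $i$ and $j$ (so $w=w[0,|w|)$), and $\per(w)\le|w|$ for its least period. Extending a word does not decrease its least period. Distinct occurrences of $w$ in another word start at least $\per(w)$ apart.

\subsection{Straight-line programs}

A \emph{straight-line program} is an acyclic list of rules $P\to a$ or $P\to P'P''$, one for each nonterminal $P$. Its \emph{size} is the number of rules. Each nonterminal produces a word, and we identify it with that word. The \emph{cut} of $P$ is the position between $P'$ and $P''$. A \emph{compressed word} is a word given as the last nonterminal of a program, all of whose rules are used. Every subword of length at least two has an occurrence that crosses the cut of some nonterminal.

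The following can be done in polynomial time, uniformly in the alphabet.

\begin{enumerate}
\item[(S1)] One can compute lengths, subwords, inverses, products, longest common prefixes, and free and cyclic reductions. A word obtained from given compressed words by $t$ operations of taking subwords, inverses and products has a program computable in time polynomial in $t$ and the original sizes. See~\cite{Sch}.

\item[(S2)] For compressed $u$ and $w$, the occurrences of $u$ that cross the cut of a given nonterminal of $w$ form an arithmetic progression, which one can compute. One can count the occurrences of $u$ in $w$, find the first and the last, and compute $\per(w)$. See~\cite{Li}.

\item[(S3)] Given a nonempty compressed $w$, one can compute compressed words $w=w_0,w_1,\dots,w_h$ with $|w_h|=1$, where $w_{j+1}$ is obtained by breaking $w_j$ into \emph{pieces} and coding the pieces injectively by letters. Each piece has length two or is a power of a letter. At each step, whether there is a break between two adjacent letters depends only on those letters. This is the recompression of Je\.z~\cite{Je2}.
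\end{enumerate}

The next lemma is a variant of the main result of~\cite{Je1}, proved by the same method.

\begin{lem}\label{lem:read}
Let $Y$ be a finite directed graph whose edges are labelled by nonempty compressed words, such that edges with the same origin have different first letters. Given a vertex $v$ and a compressed word $w$, one can compute in polynomial time, as a compressed word in the edges, the longest edge-path from $v$ whose label is a prefix of $w$.
\end{lem}

\begin{proof}
Apply (S3) to $w$. We construct graphs $Y_j$ of the same kind as $Y$, whose labels are subwords of $w_j$ specified by their positions. To get $Y_0$, discard the edges whose labels do not occur in $w$.

Given $Y_j$, subdivide each edge at the first and the last break inside its label, obtaining $Y_j'$. Call the part between two such breaks a \emph{middle} edge, and call the other edges \emph{plain}. The graph $Y_{j+1}$ has the vertices of $Y_j'$. It has the middle edges, with recoded labels. It also has an edge with a one-letter label for each path of plain edges whose label is a piece of $w_j$. These paths can be found, in compressed form, in polynomial time, because a path reading a power of a letter consists of a simple path followed by repetitions of a simple cycle and a final part of it. Edges with one-letter labels are never subdivided, so all the $Y_j$ have polynomial size.

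Let $\pi$ be the longest path from $v$ in $Y_j'$ reading a prefix of $w_j$. Every break of $w_j$ along $\pi$ is at a vertex or inside a middle edge. A middle edge of $\pi$ starts at a break, and it ends at a break unless it is the last edge of $\pi$. Hence $\pi$ is the expansion of the corresponding longest path in $Y_{j+1}$, followed either by one middle edge or by a path reading a proper prefix of a piece. We can therefore compute the longest paths for $j=h,h-1,\dots,0$ in turn, adding polynomially many rules each time.
\end{proof}

\subsection{Folding}

\begin{prop}\label{prop:fold}
Given compressed words $g_1,\dots,g_m,w\in F_N$, one can decide in polynomial time whether $w\in\langle g_1,\dots,g_m\rangle$ and, if so, compute a compressed word $U$ with $w=U(g_1,\dots,g_m)$. If the given words have length at most $2^q$, where $q\ge1$, then $\log|U|$ is bounded by a universal polynomial in $m+q$.
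\end{prop}

\begin{proof}
Let $g_0$ be a new letter. We may add it to the generators, since we can delete it from $U$ at the end.

We maintain a connected graph $\Delta$ with a base vertex. Each oriented edge has a \emph{label}, which is a possibly empty reduced word, and a \emph{tag}, which is a word in variables $x_0^{\pm1},\dots,x_m^{\pm1}$. Reversing an edge inverts both. The labels of the loops at the base vertex will always form the group $\langle g_0,\dots,g_m\rangle$, and substituting $g_i$ for $x_i$ in the tag of such a loop will give its label. Initially $\Delta$ is a rose with labels $g_i$ and tags $x_i$. The \emph{volume} of a subgraph is the total length of its labels. A subgraph is \emph{folded} if its labels are nonempty and its oriented edges with a common origin have different first letters.

The following moves are homotopy equivalences and do not increase volume.
\begin{enumerate}
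\item[(a)] Subdivide an edge. Away from the base vertex, erase a vertex of degree two and reduce the new label, or delete a hanging edge.
\item[(b)] Let $\pi$ be a path from the origin of $e$ that avoids $e^{\pm1}$ and reads a prefix of the label of $e$. \emph{Slide} the origin of $e$ along $\pi$, and delete this prefix from the label.
\item[(c)] Contract a non-loop edge with empty label.
\item[(d)] Replace a loop with label $uvu^{-1}$, where $u\neq1$ and $v$ is cyclically reduced, by an edge with label $u$ ending in a loop with label $v$.
\end{enumerate}
Tags are adjusted so that the tags of based loops do not change. In (b) we multiply the tag of $e$ on the left by that of $\pi^{-1}$. In (c) we absorb the tag of the edge into the other edges at one of its ends, not the base vertex. The loop $g_0$ is unaffected by these moves. Thus, after simplification by (a), $\Delta$ has at most $\kappa=3m+3$ edges.

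For a subgraph $Z$, let $\core(Z)$ be the result of removing its contractible components and hanging trees. Let $c(Z)\le 2m+1$ be the sum of the numbers $2b_1-1$ over its non-contractible components. A proper inclusion of cores strictly increases $c$. We maintain a chain of cores
\[
\emptyset=\Delta_0\subseteq\Delta_1\subseteq\dots\subseteq\Delta_q=\Delta,
\]
initially with $\Delta_i=\emptyset$ for $i<q$. Until $\Delta$ is folded, we repeat the following round.

If $\Delta$ has an embedded circuit all of whose labels are empty, delete one of its edges and \emph{reset} $\Delta_i=\emptyset$ for $i<q$. Otherwise let $i$ be least such that $\Delta_i$ is not folded. Let $Z$ consist of $\Delta_{i-1}$, all vertices of $\Delta_i$, and all edges of $\Delta_i$ with labels shorter than $2^{i-1}$.

{\bf Case 1.} Suppose that $\core(Z)\ne\Delta_{i-1}$. Then $i\geq2$, and we replace $\Delta_{i-1}$ by $\core(Z)$. This increases $c(\Delta_{i-1})$, and adds at most $\kappa2^{i-1}$ to the volume of $\Delta_{i-1}$.

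{\bf Case 2.} Suppose that $\core(Z)=\Delta_{i-1}$. We grow a folded subgraph $Y$, starting with $\Delta_{i-1}$ and one vertex from each contractible component of $Z$. Take the other edges of $Z$ in an order such that each starts in $Y$ and ends outside $Y$. Using Lemma~\ref{lem:read}, slide the origin of the edge as far as possible in $Y$, subdividing an edge of $Y$ if necessary. Contract the edge if its label is now empty, and add it to $Y$ otherwise.

Now take the remaining edges of $\Delta_i$ one at a time, and slide both ends as far as possible in $Y$. If the label becomes empty, stop and call the round a \emph{failure}. In this case the volume of $\Delta_i$ has dropped by at least $2^{i-1}$. Otherwise apply (d) if possible and add the result to $Y$, which stays folded. If all edges get added, then $\Delta_i$ is now folded and the round is a \emph{success}.

We finish every round by passing to cores and simplifying by (a). In Case~2 the graphs $\Delta_j$ with $j<i$ change only by subdivision. Those with $j\ge i$ keep their homotopy types and do not gain volume.

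There are at most $m$ resets. Between two of them, Case~1 occurs at most $2m+1$ times for each $i$. So the initial volume of $\Delta_i$, plus all that is added to it, is at most $(2m+1)\kappa2^i$, and there are at most $2(2m+1)\kappa$ failures with index $i$. There are at most $q$ consecutive successes. Hence the number of moves is polynomial in $m+q$.

By (S1), all labels have programs of polynomial size. Each move adds polynomially many rules to a common program for the tags, since the output of Lemma~\ref{lem:read} depends only on labels. Each move multiplies the maximal length of a tag by $O(m2^q)$. Finally, $w$ lies in the subgroup if and only if it labels a based loop in the folded graph~\cite{St}. We find this loop by Lemma~\ref{lem:read} and let $U$ be its tag.
\end{proof}

In particular, in polynomial time we can test whether an endomorphism of $F_N$ is an automorphism, and invert it. We can also test whether an automorphism $\alpha$ is inner. If it is, then $\alpha(a_1)=ca_1c^{-1}$ and $c^{-1}\alpha(a_2)c=a_1^ja_2a_1^{-j}$ as reduced words, so the only possible conjugator $ca_1^j$ can be read off and checked.

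\section{Stable laminations}\label{s:lam}

Let $n\ge N$ be the size of the input. We call a number \emph{moderate} if it is at most $2^{P(n)}$ for a universal polynomial $P$. Throughout this section $\phi$ is irreducible of infinite order, and $\Phi\in\Aut(F_N)$ is its given representative. The words $\Phi(a_i)$ have moderate length. By Proposition~\ref{prop:fold}, so do the words $\Phi^{-1}(a_i)$.

Let $X$ be the Cayley tree of $F_N$, and let $\|g\|$ denote translation length in $X$. A map $h$ between the vertex sets of two trees is a \emph{moderate quasi-isometry} if, for some moderate $M$, it has a quasi-inverse such that both maps are $M$-Lipschitz and both compositions are $M$-close to the identity. The bounded cancellation constant is polynomial in $M$. So there is a moderate $C$ such that $h$ sends every geodesic to within Hausdorff distance $C$ of the geodesic with the corresponding ends, and preserves the order of points more than $C$ apart. By the image of a line we mean this corresponding line. In particular:
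\begin{enumerate}
\item[($*$)] If an oriented line contains $[p,p']$, then its image contains, with the same orientation, the segment $[h(p),h(p')]$ shortened by $C$ at each end.
\end{enumerate}

We use the train-track terminology of~\cite{Ka14}. By~\cite[Theorem~1.7]{BH}, $\phi$ has an expanding train-track representative $f:\Gamma\to\Gamma$ with irreducible transition matrix and with at most $3N-3$ edges. A turn is \emph{taken} if it occurs in some $f^m(e)$. The Whitehead graph at each vertex, formed by the taken turns, is connected~\cite[Proposition~4.1]{Ka14}. It follows that some power of the transition matrix is positive (\cite{DKL}; see~\cite[Proposition~5.1]{Ka14}). Thus $f$ is \emph{clean} in the sense of~\cite{Ka14}.

The Perron--Frobenius eigenvalue $\lambda$ is the growth rate of a conjugacy class, so it is moderate. The entries of the transition matrix are at most $\lambda^{3N}$, so $f$ has moderate Lipschitz constant. The set of turns occurring in the $f^m$-images of edges increases strictly with $m$ until it stabilizes. Together with Wielandt's bound for primitive matrices, this gives an integer $k=O(N^2)$ such that
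\[
\text{every path $f^k(e)$ contains every taken turn, and hence every edge.}
\]

A \emph{leaf} of the stable lamination~\cite{BFH} is a line in the universal cover $\tG$ all of whose segments project to subpaths of paths $f^m(e)$. These subpaths are the \emph{leaf paths}, and each of them occurs in a leaf. Through the marking, a leaf is a pair of points of $\partial F_N$, and so it is also a line in $X$. The lift $\tilde f$ corresponding to $\Phi$ permutes the leaves without cancellation. Thus $\Phi$ permutes the leaves, and for each $m$ every leaf is a concatenation of paths $\tilde f^m(e)$.

\begin{lem}\label{lem:rec}
\begin{enumerate}
\item There is a moderate $K$ such that, for every nontrivial leaf path $\sigma$ and oriented leaf $\ell$, every segment of $\ell$ of length $K|\sigma|$ contains a lift of $\sigma$ or of $\sigma^{-1}$. It contains a lift of $\sigma$ if $\ell$ does.
\item For every $L$, any two leaves are joined by a finite sequence of leaves in which consecutive terms share a segment of length $L$.
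\item No leaf contains a periodic ray.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $m\geq0$ be the least multiple of $k$ such that all paths $f^m(e)$ have length at least $|\sigma|$. If $m>0$, then some $f^{m-k}(e_0)$ is shorter than $\sigma$, and $f^m(e_0)$ contains every $f^{m-k}(e)$ up to inversion. Hence all the $f^{m+3k}(e)$ have length at most a moderate multiple of $|\sigma|$. The path $\sigma$ lies in the $f^m$-image of a taken turn, so every $f^{m+k}(e)$ contains $\sigma^{\pm1}$.

If some $f^k(e)$ crosses an edge in both directions, then every $f^{3k}(e')$ contains every taken turn in both directions, and every $f^{m+3k}(e')$ contains $\sigma$. Otherwise a path $f^k(e)$ orients the edges of $\Gamma$ so that every leaf path is positive or negative. Then $\sigma$ and $\sigma^{-1}$ cannot both occur in $\ell$. In both cases (1) follows.

(2) For $L=1$ this is the connectivity of the Whitehead graphs. For general $L$, apply a power of $\tilde f$.

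(3) Otherwise, by (1), all leaves are translates of one axis. Distinct translates of an axis have bounded overlap, which contradicts (2).
\end{proof}

The next proposition says that some train-track is close to the given basis. For an iwip, a qualitative form of this follows from the contraction of axes~\cite{Al}. We need control that is uniform in $\phi$ and $N$.

\begin{prop}\label{prop:marking}
After changing the marking of $\Gamma$ by a power of $\phi$, there is an $F_N$-equivariant moderate quasi-isometry $\tG\to X$.
\end{prop}

\begin{proof}
For an edge $e$ of $\tG$ and $j\in\mathbb Z$, let $J_j(e)\subseteq X$ be the intersection of the lines $\Phi^j(\ell)$ over all leaves $\ell$ through $e$. Then $J_j(ge)=\Phi^j(g)J_j(e)$ for $g\in F_N$, and
\begin{equation}\label{eq:nest}
J_j(e')\subseteq J_{j+m}(e)\quad\text{whenever $e'$ lies in $\tilde f^m(e)$.}
\end{equation}
Call $j$ \emph{good} if all the $J_j(e)$ are nonempty. Large $j$ are good, and if $j$ is good then so is $j+1$.

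Each $J_0(e)$ is bounded. Otherwise the leaves through $e$ share a ray starting with $e^{\pm1}$. A translate of this oriented edge occurs later on the ray, so the ray is periodic, contrary to Lemma~\ref{lem:rec}.

{\bf Claim.} If $j$ is good and some $J_{j+k}(e_0)$ has diameter at most $B$, then there is a $12NB$-Lipschitz map $h:V\tG\to VX$ with $h(gv)=\Phi^j(g)h(v)$.

Indeed, every lift $\{e',e''\}$ of a taken turn has a translate in $\tilde f^k(e_0)$. By~\eqref{eq:nest}, $J_j(e')\cup J_j(e'')$ has diameter at most $B$. Since Whitehead graphs are connected, the union of the $J_j(e)$ over the edges at a vertex $v$ has diameter at most $6NB$. Choose $h(v)$ in this union, equivariantly. The unions for adjacent vertices intersect, which proves the claim.

Suppose that every $j$ is good. For $j\le-2k$, the set $J_{j+k}(e_0)$ lies in a translate of $J_0(e_0)$. By the claim, the elements $\phi^j$ with $j\le-2k$ then lie in a finite set, which is absurd.

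So there is a least good $j$, and some $J_{j-1}(e_0)$ is empty. The map $\Phi^{-k-1}$ is a moderate quasi-isometry of $X$. By ($*$), the diameter of $J_{j+k}(e_0)$ is moderate. The claim gives a map $h$ with moderate Lipschitz constant, which becomes equivariant when we change the marking by $\phi^j$. It sends a basis of $\pi_1\Gamma$, consisting of loops of length at most $6N$, to a basis of $F_N$ of moderate length. By Proposition~\ref{prop:fold}, the $a_i$ have moderate length in that basis. This provides the quasi-inverse.
\end{proof}

This change of marking does not affect the set of leaves in $X$. We call the labels of their segments \emph{leaf words}.

\begin{defn}[Return words and special rays]
Let $u$ be a nonempty word and $y$ a finite or infinite word. A \emph{return word} to $u$ in $y$ is a word $r=y[i,i')$, where $i<i'$ are the starting points of consecutive occurrences of $u$. Then $ru$ occurs in $y$. For finite $y$, we write $R(u,y)$ for the tuple of distinct return words in the order of their first appearance.

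A \emph{special ray} is a right-infinite word $x$ such that $ax$ and $bx$ both label rays in leaves, for two different letters $a$ and $b$.
\end{defn}

\begin{cor}\label{cor:rec}
\begin{enumerate}
\item There is a moderate $K$ such that, for every nonempty leaf word $u$ and oriented leaf $\ell$ in $X$, every subword of $\ell$ of length $K|u|$ contains $u$ or $u^{-1}$. It contains $u$ if $\ell$ does.
\item If $u$ occurs in $\ell$, then the subgroup $H$ generated by the return words to $u$ in $\ell$ contains $g^2$ for every $g\in F_N$.
\item There exists a special ray.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Let $\sigma$ be a segment of a leaf in $X$ labelled by $u$. By Proposition~\ref{prop:marking} and ($*$), this leaf has a segment $\sigma'$ in $\tG$, of length a moderate multiple of $|u|$, such that every oriented line through $\sigma'$ passes through $\sigma$ in $X$. Apply Lemma~\ref{lem:rec}(1) to $\sigma'$.

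(2) By (1), every return word $r$ has $|ru|\le(K+1)|u|$. Let $\sim$ be the equivalence relation on oriented leaves generated by sharing an oriented segment of length $K(K+1)|u|$ in $X$. Equivalent leaves contain the same words of length at most $(K+1)|u|$, and so have the same return words to $u$.

Translate $\ell$ so that an occurrence of $u$ starts at the vertex $1$. Then all occurrences of $u$ in $\ell$ start at elements of $H$. By induction the same holds in every leaf equivalent to $\ell$, since each shared segment contains an occurrence of $u$. By Lemma~\ref{lem:rec}(2), $g\ell$ is equivalent to $\ell$ or to its reverse. In both cases $g^2\ell\sim\ell$, so $g^2\in H$.

(3) By Lemma~\ref{lem:rec}(2), there are pairs of distinct leaves with arbitrarily long overlaps. Translate an endpoint of each overlap to $1$ and pass to a limit.
\end{proof}

\begin{lem}\label{lem:W}
Given $\Phi$ and an integer $d\geq1$, one can compute, in time polynomial in $n+d$, a compressed word $W$ that contains every leaf word of length at most $2^{6d}$.
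\end{lem}

\begin{proof}
Let $W$ be the concatenation of the reduced words $\Phi^t(w)$ over all $w\in F_N$ with $|w|\le2$. We show that a sufficiently large polynomial $t$ in $n+d$ works. Below, $M$ denotes various moderate numbers independent of $t$.

There is a circuit in $\Gamma$ of length at most $6N$ all of whose turns are taken. By Proposition~\ref{prop:marking}, it represents an element $g$ of moderate length with $\|\Phi^t(g)\|\ge2^{t/k}/M$. If $\|\Phi^t(w)\|\le L$ whenever $|w|\le2$, then the axes of the $\Phi^t(a_i)$ are pairwise within distance $L/2$. By Helly's theorem, some point is then moved at most $2L$ by each $\Phi^t(a_i)$. Therefore $\|\Phi^t(w)\|\ge2^{t/k}/M$ for some $w$ with $|w|\le2$.

The circuit of $\Phi^t(w)$ in $\Gamma$ is obtained by tightening a concatenation of a moderate number of paths $f^t(e)$. So it is a concatenation of a moderate number of leaf paths. By ($*$), the word $\Phi^t(w)$ contains a leaf word of length at least $2^{t/k}/M$. Once this exceeds $K2^{6d}$, Corollary~\ref{cor:rec}(1) shows that every leaf word of length at most $2^{6d}$ occurs in $\Phi^t(w)$ or in $\Phi^t(w^{-1})$.
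\end{proof}

\section{Return words and the conjugacy algorithm}\label{s:alg}

We begin with two facts about an arbitrary compressed word $y$ of size $\nu$.

\begin{lem}\label{lem:ret}
For a nonempty compressed word $u$, the tuple $R(u,y)$ has at most $3\nu$ entries and can be computed in polynomial time.
\end{lem}

\begin{proof}
For a return word $r$, some occurrence of $ru$ crosses the cut of a nonterminal $P\to P'P''$. List the last occurrence of $u$ in $P'$, the occurrences crossing the cut, and the first occurrence in $P''$. The two occurrences of $u$ in $ru$ are consecutive in this list. Those crossing the cut form an arithmetic progression and contribute a single return word. So each nonterminal contributes at most three return words. We compute them by (S2), and order them by the first occurrence of $ru$.
\end{proof}

\begin{lem}\label{lem:drop}
Let $u_0,\dots,u_m$ be nonempty words, each obtained from the previous one by adding a letter at one end, with $|u_m|\le c\per(u_0)$. Then the number of occurrences of $u_t$ in $y$ is non-increasing in $t$, and it decreases at most $(2c+1)(\nu+3)$ times.
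\end{lem}

\begin{proof}
Add a new letter at both ends of $y$. If the number decreases from $t$ to $t+1$, then some occurrence of $u_t$ is adjacent to a wrong letter on the relevant side. The word formed by $u_t$ and this letter has an occurrence crossing the cut of a nonterminal. Record this nonterminal and the position in it of the distinguished copy of $u_0$ in $u_t$.

This position is within $|u_m|$ of the cut. The records for $t<t'$ differ, since the second copy of $u_0$ extends to $u_{t+1}$ and the first does not. Distinct occurrences of $u_0$ are at least $\per(u_0)$ apart, so each nonterminal is recorded at most $2c+1$ times.
\end{proof}

From now on put
\[
I=2^d,\qquad D=I^5,
\]
where $d$ is a sufficiently large universal polynomial in $n$. Precisely, we need $I$ to exceed finitely many quantities, each the product of a moderate number independent of $d$ and a universal polynomial in $n+d$.

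\begin{defn}[Admissible pairs]
Let $y$ be a word of length $D$. A pair $(i,s)$ with $0\le i\le I<s\le D$ is \emph{admissible} for $y$ if the word $v=y[I,s)$ satisfies $\per(v)\ge I$ and $\per(v)\ge|v|/5$.
\end{defn}

There are exponentially many admissible pairs, but they give few essentially different tuples of return words.

\begin{lem}\label{lem:list}
Given $\Phi$, one can compute in polynomial time a set $\mathcal R(\Phi)$ of tuples of compressed words with the following property. If $y$ is the prefix of length $D$ of a special ray and $(i,s)$ is admissible for $y$, then $R(y[i,s),y)$ is simultaneously conjugate to a member of $\mathcal R(\Phi)$.
\end{lem}

\begin{proof}
We first find the prefixes. Take $W$ from Lemma~\ref{lem:W}. For each word $v$ of length $D$ that is a prefix or suffix of a nonterminal of $W$, and each pair of distinct entries $r,r'$ of $R(v,W)$, compute the longest common suffix of $rv$ and $r'v$. Let $\mathcal Y$ be the set of prefixes of length $D$ of the resulting words.

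Let $x$ be a special ray, with left extensions $ax$ and $bx$. The word $x[0,2D)$ occurs in $W$, and so crosses a cut. Hence it contains one of the words $v$. Let $p$ be the shortest prefix of $x$ that ends in $v$. In the leaf containing $ax$, the preceding occurrence of $v$ gives a word $rv$ ending in $ap$. Likewise we get a word $r'v$ ending in $bp$. Both have length at most $(K+1)D\le I^6$, so they occur in $W$. Their longest common suffix is $p$. Thus $x[0,D)\in\mathcal Y$.

Now let $y\in\mathcal Y$ and let $Q$ be a power of two with $I\le Q\le D$. The integers $s\le\min(D,I+10Q)$ with $\per(y[I,s))\ge Q$ form an interval. Every admissible pair has its second entry in such an interval. By Lemma~\ref{lem:drop}, the interval splits into polynomially many subintervals on which the number of occurrences of $y[I,s)$ in $y$ is constant. Find them by binary search, and choose one value $s^*$ in each. For each $s^*$, split $[0,I]$ in the same way according to the number of occurrences of $y[i,s^*)$, and choose one value $i^*$ in each part. Put all the tuples $R(y[i^*,s^*),y)$ into $\mathcal R(\Phi)$.

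If two nested words occur equally often in $y$, then every occurrence of the smaller extends to the larger. So, if $(i^*,s^*)$ is the pair chosen for $(i,s)$, the occurrences of $y[i^*,s^*)$ start exactly at the starting points of the occurrences of $y[i,s)$, shifted by $i^*-i$. The two tuples of return words are conjugate by the subword of $y$ between $i$ and $i^*$.
\end{proof}

\begin{prop}\label{prop:match}
Let $\phi$ be irreducible of infinite order, let $\psi=\theta\phi\theta^{-1}$, and let $\Phi,\Psi$ be the given representatives. Then, for some $j$, a representative of $\theta\phi^j$ maps a tuple in $\mathcal R(\Phi)$ entry by entry to a tuple in $\mathcal R(\Psi)$. Moreover, the first tuple can be chosen to generate a subgroup that contains all squares.
\end{prop}

\begin{proof}
The map $f$ also represents $\psi$, with the marking changed by $\theta$. Apply Proposition~\ref{prop:marking} to both markings, and compose one quasi-isometry with the quasi-inverse of the other. Since $\psi\theta=\theta\phi$, this shows that some $\theta\phi^j$ has a representative $\Theta$ that is a moderate quasi-isometry of $X$. It maps the leaves of $\phi$ to the leaves of $\psi$.

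Let $x$ be a special ray for $\phi$, realized as the intersection of two leaves $\ell,\ell_1$ that merge at the vertex $1$. Their images merge at a vertex at moderate distance from $1$. Composing $\Theta$ with an inner automorphism, we may assume that this vertex is $1$. Then the intersection of the images is a special ray $x'$ for $\psi$, contained in $\ell'=\Theta(\ell)$. We identify subwords of $x$ and $x'$ with the corresponding segments of $X$.

Put $y=x[0,D)$ and $y'=x'[0,D)$. By Corollary~\ref{cor:rec}(1), every subword of $\ell$ of length at most $I^4$ occurs in $y$, and likewise for $\ell'$ and $y'$. Let $M\geq2$ be a moderate bound for the Lipschitz and cancellation constants of $\Theta^{\pm1}$, and for the constants $K$ of both laminations. Put $E=100M^3$.

{\bf Claim 1.} There is $s_0$ such that $z=x[I^2,s_0)$ satisfies $I^3\le|z|\le MI^3$ and $\per(z)\ge|z|/2$.

Start with $|z|=I^3$. If its least period $q$ is less than $|z|/2$, extend $z$ to the right until it first fails to have period $q$. This happens by length $K(q+1)$, since otherwise $\ell$ would be periodic by Corollary~\ref{cor:rec}(1). Suppose that the extended word had a period $q'\le(|z|-1)/2$. By the Fine--Wilf theorem, $z$ without its last letter would have period $\gcd(q,q')$. Then so would $z$, and $z$ would have period $q$. This proves Claim~1.

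{\bf Claim 2.} There are $s\in[s_0+I^2,s_0+2I^2]$ and $i\in[E,I/E]$ such that every occurrence in $\ell$ of $u^-=x[i+E,s-E)$ extends to an occurrence of $u^+=x[i-E,s+E)$.

By the proof of Lemma~\ref{lem:list}, $y$ has a program of size polynomial in $n+d$. The words $x[I,t)$ with $s_0\le t\le s_0+3I^2$ contain $z$ and have length at most $2|z|$. By Lemma~\ref{lem:drop}, the number of their occurrences in $y$ changes only polynomially many times. So we can choose $s$ such that it is constant for $|t-s|\le E$. In the same way, choose $i$ such that the number of occurrences of $x[t,s+E)$ is constant for $|t-i|\le E$.

An occurrence of $u^-$ in $y$ contains one of $x[I,s-E)$. So it extends to the right, and then to the left, to an occurrence of $u^+$. The same holds in $\ell$, because all subwords of $\ell$ of length $|u^+|$ occur in $y$. This proves Claim~2.

Put $u=x[i,s)$. The pair $(i,s)$ is admissible for $y$ by Claim~1. Let $u'=x'[i',s')$ be the segment whose ends are the points of $x'$ nearest to the $\Theta$-images of the ends of $u$. Then $i'\le Mi+M\le I$ and $10I^2\le s'\le 3M^2I^3$.

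{\bf Claim 3.} The word $v'=x'[I,s')$ satisfies $\per(v')\ge|v'|/5$. Hence $(i',s')$ is admissible for $y'$.

Otherwise $v'$ lies on the axis of some element $\Theta(g)$, and contains two vertices $b$ and $\Theta(g)^5b$. Under $\Theta^{-1}$, the initial vertex of $v'$ goes to within $MI$ of $1$, and its terminal vertex goes to within $M^2$ of the end of $u$. By ($*$), the axis of $g$ contains $z$. Therefore $\|g\|\ge\per(z)\ge|z|/2$, and the vertices $\Theta^{-1}(b)$ and $g^5\Theta^{-1}(b)$ are at least $5|z|/2$ apart. But both lie within $E$ of the segment $x[0,s)$, whose length is at most $2|z|$. This contradiction proves Claim~3.

For a segment $\sigma$ of $\ell$, let $G(\sigma)$ be the set of $g\in F_N$ such that $g\sigma$ lies in $\ell$ with the same orientation. Define $G'(u')$ similarly, using $\ell'$. Applying ($*$) to the lines $g^{-1}\ell$ and their images gives
\[
G(u^+)\subseteq\Theta^{-1}\bigl(G'(u')\bigr)\subseteq G(u^-).
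\]
By Claim~2, $G(u^+)=G(u)=G(u^-)$. Thus $\Theta(G(u))=G'(u')$.

Both $u$ and $u'$ have least period greater than $I$, so they are the first occurrences of these words in $x$ and $x'$. Let $g_0u,g_1u,\dots$, with $g_0=1$, be the successive occurrences of $u$ in $x$. They are at least $|z|/2$ apart, so $\Theta$ preserves their order. Hence the successive occurrences of $u'$ in $x'$ are $\Theta(g_0)u',\Theta(g_1)u',\dots$. If $p$ and $p'$ are the initial vertices of $u$ and $u'$, then the $t$-th return words in the two rays are
\[
p^{-1}g_{t-1}^{-1}g_t\,p\qquad\text{and}\qquad (p')^{-1}\Theta(g_{t-1}^{-1}g_t)\,p'.
\]
All return words already appear in $y$ and $y'$. So an automorphism in the outer class of $\Theta$ maps $R(u,y)$ to $R(u',y')$. The proposition now follows from Lemma~\ref{lem:list} and Corollary~\ref{cor:rec}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Compute $\mathcal R(\Phi)$ and $\mathcal R(\Psi)$. The time bounds in Lemmas~\ref{lem:W} and~\ref{lem:list} hold for any automorphism, so this needs no assumption on $\psi$.

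For every pair of tuples $R\in\mathcal R(\Phi)$ and $R'\in\mathcal R(\Psi)$ of equal length, do the following, discarding the pair if a step fails. Using Proposition~\ref{prop:fold}, write $a_i^2=U_i(R)$ for $i=1,\dots,N$. Using cyclic reduction, find the square root $b_i$ of $U_i(R')$. Check that $a_i\mapsto b_i$ defines an automorphism $\Theta$, and that $\Psi^{-1}\Theta\Phi\Theta^{-1}$ is inner. Output the outer class of $\Theta$.

This takes polynomial time, and every output conjugates $\phi$ to $\psi$. Conversely, let $\theta$ be a conjugator. Square roots in $F_N$ are unique. So, for the pair of tuples given by Proposition~\ref{prop:match}, the procedure outputs an element of $\theta\langle\phi\rangle$.
\end{proof}

\section{Further consequences}

\begin{cor}\label{cor:roots}
Let $\phi\in\Out(F_N)$ be irreducible of infinite order. In polynomial time, uniformly in $N$, one can:
\begin{enumerate}
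\item compute generators of the centralizer of $\phi$;
\item list all roots of $\phi$;
\item if $F_N\rtimes_\phi\mathbb Z$ has first Betti number one, decide whether it is isomorphic to a given group $F_{N'}\rtimes_\psi\mathbb Z$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Apply Theorem~\ref{thm:A} with $\psi=\phi$, and take $\phi,\theta_1,\dots,\theta_r$.

(2) If $\rho^m=\phi$ with $m\ge1$, then $\rho$ is irreducible of infinite order, and $\rho=\theta_i\phi^j$ for some $i$ and $j$. By Section~\ref{s:lam}, its stretch factor satisfies $\lambda(\rho)^k\ge2$ with $k=O(N^2)$. The elements $\phi=\rho^m$ and $\theta_i^{\pm1}=\rho^{\pm(1-mj)}$ have moderate Lipschitz constants. So $m$ and $|j|$ are polynomially bounded, and we can test all the possibilities.

(3) When the first Betti number is one, the fiber is the kernel of every surjection to $\mathbb Z$. So the groups are isomorphic if and only if $N=N'$ and $\phi$ is conjugate to $\psi$ or to $\psi^{-1}$.
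\end{proof}

Finally, removing the hypothesis on $\phi$ from Theorem~\ref{thm:A} would put graph isomorphism in~$\mathsf P$.

\begin{prop}\label{prop:GI}
Graph isomorphism reduces in polynomial time to the conjugacy problem in $\Out(F_N)$ with $N$ part of the input.
\end{prop}

\begin{proof}
It suffices to compare simple graphs $Y,Y'$, each with $p$ vertices and $q$ edges. Adding isolated vertices, we may assume that $p>2q+1$. Put $N=p+2q$. Take a basis of $F_N$ with an element $a_v$ for each vertex of $Y$ and an element $t_{uv}$ for each oriented edge. Define $\Phi_Y(a_v)=a_v$ and $\Phi_Y(t_{uv})=t_{uv}[a_u,a_v]$. Isomorphic graphs give conjugate automorphisms.

Conversely, suppose that the outer classes of $\Phi_Y$ and $\Phi_{Y'}$ are conjugate. Both fixed subgroups have rank at least $p$, as one sees in homology. By~\cite[Corollary~6.4]{BH}, the sum of the numbers $\max(0,\rank\Fix(\Phi)-1)$, over the representatives $\Phi$ of an outer class up to conjugation by inner automorphisms, is at most $N-1$. Since $2(p-1)>N-1$, it follows that $\Phi_Y$ and $\Phi_{Y'}$ are conjugate in $\Aut(F_N)$.

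The quotient of $F_N$ by the relations $g=\Phi_Y(g)$ is the right-angled Artin group of $Y$ with $2q$ isolated vertices added. So the two right-angled Artin groups are isomorphic, and $Y\cong Y'$ by a theorem of Droms~\cite{Dr}.
\end{proof}

\end{document}
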